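\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Qb{{\overline{\mathbb Q}}}
\def\cA{{\mathcal A}}
\def\cJ{{\mathcal J}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Vol}{Vol}

\title{Almost all hypersurfaces of large degree in abelian varieties\\ have no rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this article we show that, in each sufficiently large fixed degree, 100\% of the hypersurfaces in an abelian variety over $\Q$ have no rational point, and we count the exceptions asymptotically. The count is uniform as the abelian variety moves. It therefore gives families that fill out entire components of the moduli space of surfaces of general type, and in which 100\% of the locally soluble members fail the Hasse principle.

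Let $N=\binom{M+n}{n}$ be the number of monomials of degree $n$ on $\P^M$. The height $H(F)$ of an integral form $F$ is the largest absolute value of a coefficient, and $H(y)$ denotes the usual height of a rational point $y$ of a projective space. For a closed subvariety $Y\subset\P^M$ over $\Q$, put
$$\mathcal N(Y;X):=\#\{F\in\Z^N: H(F)\le X,\ \ F(y)=0\text{ for some }y\in Y(\Q)\}.$$
There is no restriction on the height of $y$. If $v(y)\in\Z^N$ is the vector of degree $n$ monomials in coprime integer coordinates of $y$, then about $c(y)X^{N-1}$ forms of height at most $X$ vanish at $y$, where
$$c(y):=\frac{\Vol\bigl([-1,1]^N\cap v(y)^\perp\bigr)}{\|v(y)\|_2}\asymp H(y)^{-n}.$$
Set $c(Y):=\sum_{y\in Y(\Q)}c(y)$. For $n>M+1$ this sum converges and is bounded independently of $Y$.

Let $B$ be a variety over $\Q$, given as a locally closed subset of a projective space. Let $\cA\to B$ be an abelian scheme of relative dimension $g\ge2$, with fibers $A_b$. Our first result is the following.

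\begin{theorem}\label{main}
Fix an embedding $\cA\subset\P^M\times B$. There is an $n_0$ such that, for each $n\ge n_0$,
$$\mathcal N(A_b;X)=c(A_b)X^{N-1}+O(X^{N-3/2})$$
for all $X\ge2$ and all $b\in B(\Q)$ with $H(b)\le X$. The implied constant depends only on the embedded family and on $n$.
\end{theorem}

Thus the proportion of hypersurfaces having a rational point is $O(1/X)$, whatever the rank of $A_b(\Q)$, even when $b$ is as large as the coefficients of the hypersurface.

For example, let $q$ be a nonsingular integral ternary quartic form and $J_q$ the Jacobian of the curve $q=0$. We embed these threefolds in a common $\P^M$ as described in \S\ref{moduli}. Consider the surfaces
$$S_{q,F}:=J_q\cap\{F=0\},$$
ordered by $\max\{H(q),H(F)\}$. Call a variety {\it locally soluble} if it has a point over every completion of $\Q$.

\begin{corollary}\label{complete}
Fix any sufficiently large $n$. The family $S_{q,F}$ dominates an irreducible component of the moduli space of surfaces of general type. Among its members of height at most $X$, a positive proportion are locally soluble, and a proportion $O(1/X)$ have a rational point.
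\end{corollary}

The ambient variety need not be abelian. It may be simply connected, or even geometrically rational.

\begin{theorem}\label{quot}
Let $Y\subset\P^M$ be a projective variety over $\Q$ of dimension at least $2$. Suppose there is a finite surjective morphism onto $Y$ from an abelian variety over $\Q$ that is \'etale over the complement of finitely many points. Then, for each sufficiently large $n$,
$$\mathcal N(Y;X)=c(Y)X^{N-1}+O(X^{N-3/2}).$$
\end{theorem}

This includes all Kummer varieties. When $Y$ is a surface, it concerns curves of a fixed genus.

\begin{corollary}\label{hasse}
For $Y$ as in Theorem~\ref{quot} and each sufficiently large $n$, a positive proportion of the degree $n$ sections of $Y$ are locally soluble, and $100\%$ of these fail the Hasse principle.
\end{corollary}

The main terms above come from points of small height and are easy to find. The difficulty is to exclude points of arbitrarily large height, for which no effective bound is available to us. We do this with a saving whose exponent grows linearly in $n$.

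\begin{theorem}\label{large}
Let $\phi:\cA\to\P^M$ be a morphism over $\Q$ that is finite on each fiber, and fix $C\ge1$ and $0<\eta\le1$. There exist $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$ and $X\ge2$. Let $b\in B(\Q)$, and let $K$ be a number field, with
\begin{equation}\label{range}
H(b)\le X^C,\qquad [K:\Q]\le C,\qquad |\Disc K|\le X^C.
\end{equation}
Then the number of integral forms of degree $n$ and height at most $X$ that vanish at some
$$y\in\P^M(\Q)\cap\phi(A_b(K))\quad\text{with}\quad H(y)>X^\eta$$
is $O(X^{N-\delta n})$. The implied constant is independent of $X$, $b$ and $K$.
\end{theorem}

Our strategy is to place the points of all the hypersurfaces in the single Euclidean space $A_b(K)\otimes\R$. The inequalities of Vojta~\cite{V1}, Faltings~\cite{Fa} and R\'emond~\cite{R1} compare points lying on one subvariety. By interpolating over an auxiliary curve of genus two, we apply them to points on {\it different} hypersurfaces. It follows that all the large points, on all but few of the hypersurfaces, fall into $X^{O(\log n)}$ tight clusters. Next, an argument in the manner of Mumford~\cite{Mu} shows that any $g$ hypersurfaces meeting the same cluster have translates that share a curve. This is an algebraic condition on the $g$ forms, of codimension at least $n-g^2$. So each cluster meets only a proportion $O(X^{g-n/g})$ of the hypersurfaces, and for large $n$ this outweighs the number of clusters. The margin is wide enough that the trivial bound $O(\log X)$ for the rank suffices.

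The problem comes from the expectation, formulated by Poonen and Voloch~\cite{PV} for hypersurfaces in projective space, that a random variety of general type has no rational point. For curves of genus two, Stoll~\cite{St} conjectured an asymptotic formula whose constant is, like $c(Y)$, a sum over the possible points. Bhargava~\cite{Bh} proved that the upper density of hyperelliptic curves of genus $g$ with a rational point tends to $0$ as $g\to\infty$. Related theorems treat odd degree models~\cite{PS}, points of odd degree~\cite{BGW}, and other global fields~\cite{BSW}. These proofs count Selmer elements, and in each fixed genus they leave a positive proportion of curves undecided. On the Fano side, Browning, Le Boudec and Sawin~\cite{BLS} proved the Hasse principle for almost all hypersurfaces of dimension at least three.

We do not settle the fixed genus conjecture for all hyperelliptic curves, or the conjecture of Poonen and Voloch; \S\ref{limits} explains why the method stops short of them. To our knowledge, however, Corollary~\ref{complete} is the first unconditional instance of the expected 100\% failure of the Hasse principle over a full moduli component of varieties of general type. A proof of Vojta's conjecture has recently been announced by Alp\"oge and a colleague, as reported in~\cite[\S1.4]{Tu}. We make no use of it.

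Several ideas in the proof are due to others. Allowing the target of a Diophantine inequality to move, with small height, goes back to Vojta~\cite{V2}. Dill~\cite{Di} has given a form of R\'emond's inequality for points on different varieties. The use of R\'emond's explicit constants in a family follows Dimitrov, Gao and Habegger~\cite{DGH}.

In Section~\ref{heights} we collect height and rank estimates that are uniform in $b$. In Section~\ref{repulsion} we prove the two inequalities for points on different hypersurfaces. In Section~\ref{counting} we count hypersurfaces and prove Theorem~\ref{large}. The remaining results are deduced in Section~\ref{mainproof}, and Section~\ref{examples} gives examples.

\section{Heights and Mordell--Weil groups in a family}\label{heights}

In Sections~\ref{heights}--\ref{counting} we work in the setting of Theorem~\ref{large}, with $n\ge2$, and write $A=A_b$. Implied constants may depend on $\cA$, $\phi$, $C$ and $\eta$. {\it They depend on $n$ only when a subscript says so.} We may and do assume that $X$ is large in terms of $n$. For a form $F$ of degree $n$, let
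$$D_F:=\{P\in A:F(\phi(P))=0\}.$$
The letter $h$ denotes the absolute logarithmic height of a point or a form, or the nonnegative height of a projective variety as in~\cite{BGS}.

\subsection{Uniform height estimates}

It suffices to prove Theorem~\ref{large} on each piece of a finite stratification of $B$. By noetherian induction we may therefore assume that $B$ is affine and that the following data, which exist over the generic point, extend over $B$:
\begin{itemize}
\item an embedding $\cA\subset\P^R\times B$ that is given on each fiber by a symmetric line bundle and is projectively normal;
\item finitely many tuples of forms that represent addition, subtraction, duplication and $\phi$ in these coordinates, with at least one tuple valid at each point.
\end{itemize}
This auxiliary embedding need not be $\phi$. Let $|P|^2$ be the associated N\'eron--Tate height on $A(\Qb)$, with pairing $\langle\,,\rangle$.

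The coefficients of the above forms are regular functions on $B$. By (\ref{range}), their specializations at $b$ have height $O(\log X)$. Shrinking $B$ further, the same holds for a Chow form of $A$, and the Silverman--Tate estimate~\cite{Si} applies. Thus
\begin{equation}\label{tate}
h(A)\ll\log X,\qquad h(P)=|P|^2+O(\log X)\quad\text{for all }P\in A(\Qb).
\end{equation}

We use the arithmetic B\'ezout inequality~\cite{BGS} in the following form. Let $V$ be an irreducible subvariety of a fixed projective space, and $G$ a form of degree $e$ not vanishing on $V$. Then every component $W$ of $V\cap\{G=0\}$ satisfies
\begin{equation}\label{bezout}
\deg W\le e\deg V,\qquad h(W)\ll e\,h(V)+(h(G)+e)\deg V.
\end{equation}

\subsection{Covering the Mordell--Weil space}

Part (a) of the next lemma is standard; compare~\cite{OT}.

\begin{lemma}\label{cover}
\begin{itemize}
\item[\rm(a)] The rank $r$ of $A(K)$ is $O(\log X)$.
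\item[\rm(b)] For $T\ge2$, a ball of radius $Tt$ in $A(K)\otimes\R$ can be covered by $X^{O(\log T)}$ sets of diameter at most $t$.
\item[\rm(c)] For $T\ge2$, there are at most $X^{O(\log T)}$ points $P\in A(K)$ with $|P|^2\le T\log X$.
\end{itemize}
\end{lemma}

\begin{proof}
Spread out $\cA\to B$ over $\Z[1/\Delta_0]$ for some integer $\Delta_0$. The affine coordinates of $b$ have denominators at most $X^{O(1)}$. Hence $A$ has good reduction away from an integer $\Delta\le X^{O(1)}$, which we take to be divisible by $2\Disc K$. The field $K'=K(A[2])$ has bounded degree and is unramified away from $\Delta$. Its discriminant, and therefore its class number, is at most $X^{O(1)}$.

Let $\Sigma\subset K'^\times/K'^{\times2}$ be the group of classes with even valuation at every prime not dividing $\Delta$. The unit theorem and the class number bound give $\dim_{\mathbb F_2}\Sigma\ll\log X$. The Kummer map embeds $A(K')/2A(K')$ in $\Sigma^{2g}$, proving (a).

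By comparison of volumes, a ball of radius $Tt$ in $\R^r$ is covered by $(1+4T)^r$ balls of radius $t/2$. With (a), this gives (b).

For (c), apply (b) with $t=\sqrt{\log X}$. By (\ref{tate}), the difference of two points in the same covering set has height $O(\log X)$. There are only $X^{O(1)}$ points of $\P^R$ of such height and of degree at most $C$. So each covering set contains the images of at most $X^{O(1)}$ points of $A(K)$.
\end{proof}

\section{Points lying on different hypersurfaces}\label{repulsion}

By a {\it coset} we mean a translate, over $\Qb$, of an abelian subvariety of positive dimension. An integral form $F$ of degree $n$ is {\it good} if $H(F)\le X$ and $D_F$ contains no coset. In particular, $D_F\ne A$ when $F$ is good.

\subsection{Points of very different sizes}

The deep input is the following theorem of R\'emond~\cite[\S1]{R1}; see also~\cite{R2}. We retain only the shape of his explicit constants.

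\begin{theorem}[R\'emond]\label{remond}
Let $A'\subset\P^{R'}$ be an abelian variety over $\Qb$, in a projectively normal embedding by a symmetric line bundle. Let $h_0\ge1$ bound both the height of the formulas for addition and subtraction on $A'$ and the difference between the Weil and N\'eron--Tate heights. Let $V\subset A'$ be an irreducible closed subvariety, and put
$$m=\dim V+1,\qquad\Lambda=(2\deg V)^{k},$$
where $k$ is a suitable constant depending only on $R'$. Suppose that $x_1,\dots,x_m\in V(\Qb)$ satisfy $|x_1|^2\ge\Lambda\,(h(V)+h_0)$ and, for $1\le i<m$,
$$|x_{i+1}|\ge\Lambda|x_i|,\qquad\langle x_i,x_{i+1}\rangle\ge(1-\Lambda^{-1})|x_i|\,|x_{i+1}|.$$
Then some $x_i$ lies on a coset contained in $V$.
\end{theorem}

Two features matter below: $\Lambda$ is polynomial in the degree, and the threshold for $|x_1|^2$ is linear in $h(V)$ and $h_0$.

\begin{proposition}\label{vojta}
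For every sufficiently large constant $\kappa$, independent of $n$, the following holds. There do not exist good forms $F_1,\dots,F_{g+1}$ and points $P_i\in D_{F_i}(\Qb)$ such that $|P_1|^2\ge n^\kappa\log X$ and, for $1\le i\le g$,
$$|P_{i+1}|\ge n^\kappa|P_i|,\qquad\langle P_i,P_{i+1}\rangle\ge(1-n^{-\kappa})|P_i|\,|P_{i+1}|.$$
\end{proposition}

\begin{proof}
Fix, once and for all, a curve $\Gamma$ of genus two over $\Qb$ embedded in its Jacobian $J$. Fix also a nonconstant function $\tau$ on $\Gamma$, and points $z_1,\dots,z_{g+1}\in\Gamma(\Qb)$ with $\tau(z_i)=i$. Let $\ell_1,\dots,\ell_{g+1}$ be the Lagrange interpolation polynomials at $1,\dots,g+1$.

Suppose that the $F_i$ and $P_i$ exist. For a further form $F_0$ of degree $n$, let $V\subset A\times\Gamma$ be the zero locus of
\begin{equation}\label{interp}
\sum_{i=1}^{g+1}\ell_i(\tau(z))\,F_i(\phi(P))\;+\;F_0(\phi(P))\prod_{i=1}^{g+1}(\tau(z)-i),
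\end{equation}
viewed as a section of $\phi^*\mathcal O(n)\boxtimes\tau^*\mathcal O(g+1)$. The fiber of $V$ over $z_i$ is $D_{F_i}$. Hence $x_i:=(P_i,z_i)$ lies on $V$.

We claim that $V$ is irreducible for general $F_0$. The linear system spanned by the sections (\ref{interp}) has base locus $\bigcup_iD_{F_i}\times\tau^{-1}(i)$, which has codimension two. The rational map it defines has image of dimension at least $g\ge2$, since $\phi$ is finite on $A$. The claim follows from Bertini's theorem. Tuples of roots of unity are Zariski dense in $\A^N$, so we may choose such an $F_0$ with $h(F_0)=0$.

Give $J$ a fixed symmetric, projectively normal embedding, and give $A'=A\times J$ the Segre embedding. By Section~\ref{heights} we may take $h_0\ll\log X$. Substitute into (\ref{interp}) formulas for $\phi$ and $\tau$ that are valid at $x_1$. This exhibits $V$ as a component of the proper intersection of $A\times\Gamma$ with a hypersurface of degree $O(n)$ and height $O(n\log X)$. By (\ref{tate}) and (\ref{bezout}),
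$$\dim V=g,\qquad\deg V\ll n,\qquad h(V)\ll n\log X.$$
So there is a constant $\kappa_0$, independent of $n$, with $\Lambda\le n^{\kappa_0}$ and $\Lambda(h(V)+h_0)\le n^{\kappa_0}\log X$.

Take $\kappa\ge\kappa_0+2$. The $z_i$ are fixed, while $|P_i|^2\ge\log X$. For large $X$, the points $x_i$ therefore satisfy the inequalities of Theorem~\ref{remond}, and some $x_i$ lies on a coset contained in $V$. The image of this coset in $J$ is a translate of an abelian subvariety inside $\Gamma$. As $\Gamma$ has genus two, that image is the point $z_i$. The coset thus lies in $D_{F_i}\times\{z_i\}$, contradicting the goodness of $F_i$.
\end{proof}

\subsection{Points close to one another}

Call a $g$-tuple $(F_1,\dots,F_g)$ of forms of degree $n$ {\it excessive} if there exist $\gamma_1,\dots,\gamma_g\in A(\Qb)$ such that $\bigcap_i(D_{F_i}-\gamma_i)$ has positive dimension.

\begin{proposition}\label{mumford}
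For every sufficiently large constant $\kappa$, independent of $n$, the following holds. Let $F_1,\dots,F_g$ be good forms, and let $P_i\in D_{F_i}(\Qb)$ satisfy
$$|P_1|^2\ge n^\kappa\log X,\qquad|P_i-P_1|\le n^{-\kappa}|P_1|\quad(1\le i\le g).$$
Then $(F_1,\dots,F_g)$ is excessive.
\end{proposition}

\begin{proof}
Put $\gamma_i=P_i-P_1$, so that $P_1\in\bigcap_i(D_{F_i}-\gamma_i)$. If the tuple is not excessive, then $P_1$ is an isolated point of this intersection.

Compose $F_i$ with a formula for $\phi$ valid at $P_i$ and with an addition formula valid at $(P_1,\gamma_i)$. By (\ref{tate}), we obtain a form of degree $O(n)$ and height $O(n(|\gamma_i|^2+\log X))$ that cuts out $D_{F_i}-\gamma_i$ near $P_1$.

Intersect $A$ with these $g$ forms in turn, keeping at each step a component through $P_1$. The dimension must drop each time, because $P_1$ is isolated at the end. Applying (\ref{bezout}) $g$ times, and then (\ref{tate}), gives
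$$|P_1|^2\ll n^g\bigl(\max_i|\gamma_i|^2+\log X\bigr)\le n^g(n^{-2\kappa}+n^{-\kappa})|P_1|^2.$$
For large $\kappa$ this is impossible for every $n\ge2$.
\end{proof}

From now on, fix $\kappa\ge2$ so that both propositions hold.

\section{Counting hypersurfaces of bounded height}\label{counting}

\subsection{Degenerate forms and tuples}

We need two elementary facts.
\begin{itemize}
\item[(i)] Vanishing on an infinite subset of $\P^M$ imposes at least $n+1$ independent linear conditions on forms of degree $n$. Indeed, any $n+1$ distinct points impose independent conditions.
\item[(ii)] Let $Z\subset B\times\A^k$ be constructible, with all fibers $Z_b$ of dimension at most $e$. Then each $Z_b$ has $O_Z(X^e)$ points in $[-X,X]^k\cap\Z^k$. Indeed, the closures of the $Z_b$ have bounded degree, and one slices them by coordinate hyperplanes.
\end{itemize}

\begin{lemma}\label{degenerate}
Among integral forms of degree $n$ and height at most $X$:
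\begin{itemize}
\item[\rm(a)] the number that are not good is $O_n(X^{N-n+g})$;
\item[\rm(b)] the number of excessive $g$-tuples is $O_n(X^{gN-n+g^2})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that $D_F$ contains a coset $P+E$. We first recall the standard reason why it contains one of degree $O_n(1)$. Let $W$ be a component of $\bigcap_{e\in E}(D_F-e)$ through $P$. It is $E$-invariant, as $E$ is connected. By B\'ezout's theorem, every component of an intersection of any number of subvarieties of bounded degree has bounded degree. So $\deg W=O_n(1)$. For the same reason, the identity component $E'\supset E$ of the stabilizer $\bigcap_{w\in W}(W-w)$ has degree $O_n(1)$. Finally, $P+E'\subset W\subset D_F$.

Cosets of bounded degree form a constructible subset of a relative Chow variety. Hence the pairs $(b,F)$ for which $D_F$ contains a coset form a constructible set. For a fixed abelian subvariety $E\ne0$, fact (i) shows that the forms vanishing on some translate of $E$ make up a set of dimension at most $N-n+g$. A complex abelian variety has only countably many abelian subvarieties. Each fiber of our constructible set therefore has dimension at most $N-n+g$, and (ii) applies.

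(b) Fix $\gamma_1,\dots,\gamma_g$, and suppose that $\bigcap_i(D_{F_i}-\gamma_i)$ has positive dimension. Let $j$ be the first index at which the successive intersections fail to be proper. Then $F_j$ vanishes on $\phi(W+\gamma_j)$ for some component $W$ of $\bigcap_{i<j}(D_{F_i}-\gamma_i)$, where $W=A$ if $j=1$. Here $\dim W=g-j+1\ge1$, so $\phi(W+\gamma_j)$ is infinite.

Given $F_1,\dots,F_{j-1}$, there are finitely many choices of $W$. By (i), the tuples in question have codimension at least $n$. Letting the $\gamma_i$ vary, we find that the excessive tuples form a set of dimension at most $gN-n+g^2$. Excessiveness is a closed condition on $(b,F_1,\dots,F_g)$, by properness and semicontinuity of fiber dimension. So (ii) applies again.
\end{proof}

\subsection{Forms with a point of large canonical height}

Call a point $P\in A(K)$ {\it large} if $|P|^2\ge n^\kappa\log X$.

\begin{proposition}\label{clusters}
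The number of good forms $F$ for which $D_F$ contains a large point is $O_n(X^{N-n/g+O(\log n)})$.
\end{proposition}

\begin{proof}
Let $\mathcal T\subset A(K)$ be the set of large points that lie on $D_F$ for at least one good $F$. By Lemma~\ref{cover}(b), the unit sphere of $A(K)\otimes\R$ is covered by $X^{O(\log n)}$ sets of diameter at most $n^{-\kappa/2}$. Any two vectors $P,Q$ in the cone over one of these sets satisfy
$$\langle P,Q\rangle\ge(1-n^{-\kappa})|P|\,|Q|.$$

Consider a cone that meets $\mathcal T$. Choose in it a point $P_1\in\mathcal T$ of least norm. Having chosen $P_i$, choose $P_{i+1}\in\mathcal T$ in the cone of least norm subject to $|P_{i+1}|\ge n^\kappa|P_i|$, if there is one. By Proposition~\ref{vojta}, at most $g$ points can be chosen. Hence the points of $\mathcal T$ in this cone lie in at most $g$ shells
$$t\le|P|\le n^\kappa t.$$
By Lemma~\ref{cover}(b), each shell is a union of $X^{O(\log n)}$ sets of diameter at most $n^{-\kappa}t$. Altogether, $\mathcal T$ is a union of $X^{O(\log n)}$ subsets, which we call {\it clusters}, such that
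$$|P-Q|\le n^{-\kappa}|P|$$
whenever $P$ and $Q$ belong to the same cluster.

Fix a cluster, and let $\mathcal S$ be the set of good $F$ such that $D_F$ meets it. By Proposition~\ref{mumford}, every element of $\mathcal S^g$ is excessive. Lemma~\ref{degenerate}(b) now gives
\begin{equation}\label{percluster}
\#\mathcal S\ll_nX^{N-n/g+g}.
\end{equation}
Summing over the clusters proves the proposition.
\end{proof}

\subsection{Forms vanishing at a given point}

\begin{lemma}\label{onepoint}
Let $y\in\P^M(\Q)$ satisfy $H(y)>X^\eta$. Then $O_n(X^{N-\eta n/M})$ integral forms of degree $n$ and height at most $X$ vanish at $y$.
\end{lemma}

\begin{proof}
We may assume that $y_0\ne0$. Since $H(y)\le\prod_{j=1}^MH(y_0:y_j)$, some ratio $y_j/y_0=u/v$, in lowest terms, has $T:=\max\{|u|,|v|\}>X^{\eta/M}$.

Fix all coefficients of $F$ except those, $a_0,\dots,a_n$, of the monomials in the coordinates numbered $0$ and $j$. The equation $F(y)=0$ then prescribes the value of $\sum_ka_ku^kv^{n-k}$. Suppose that $T=|v|$; the other case is symmetric. The prescribed value determines $a_n$ modulo $v$. Once $a_n$ is chosen, it determines $a_{n-1}$ modulo $v$, and so on, until $a_0$ is determined exactly. The number of forms is therefore at most
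$$(2X+1)^{N-n-1}(2X/T+1)^n\ll_nX^{N-1-\eta n/M}.$$
\end{proof}

\subsection{Proof of Theorem~\ref{large}}

Let $F$ be one of the forms to be counted. Then $F(\phi(P))=0$ for some $P\in A(K)$ such that $\phi(P)$ is rational and of height greater than $X^\eta$.

If $F$ is not good, it is counted by Lemma~\ref{degenerate}(a). If $F$ is good and $P$ is large, it is counted by Proposition~\ref{clusters}. Otherwise $P$ is one of $X^{O(\log n)}$ points, by Lemma~\ref{cover}(c), and we apply Lemma~\ref{onepoint} to each of these. The total is
$$\ll_nX^{N-n+g}+X^{N-n/g+O(\log n)}+X^{N-\eta n/M+O(\log n)}.$$
The constants in the exponents do not depend on $n$. The theorem follows with $\delta=\frac12\min\{1/g,\eta/M\}$ and $n_0$ sufficiently large. $\Box$

\section{Proofs of the main theorems}\label{mainproof}

Implied constants may now depend on $n$.

\subsection{The main term}

Take $\eta=1/(4M+4)$ and $n\ge3M+3$. For a closed subvariety $Y\subset\P^M$, let $\mathcal N_0(Y;X)$ be the number of integral forms of degree $n$ and height at most $X$ that vanish at some $y\in Y(\Q)$ with $H(y)\le X^\eta$.

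\begin{lemma}\label{mainterm}
We have $\mathcal N_0(Y;X)=c(Y)X^{N-1}+O(X^{N-3/2})$, uniformly in $Y$.
\end{lemma}

\begin{proof}
There are $O(X^{1/4})$ points of $\P^M(\Q)$ with $H(y)\le X^\eta$. The integral forms vanishing at $y$ make up a lattice of rank $N-1$ and covolume $\|v(y)\|_2$, whose successive minima are all at least $1$. The standard lattice point estimate gives $c(y)X^{N-1}+O(X^{N-2})$ of them in the box, uniformly in $y$.

The forms vanishing at two distinct points lie in a subspace of codimension two, which contains $O(X^{N-2})$ integral points of the box. By inclusion--exclusion,
$$\mathcal N_0(Y;X)=X^{N-1}\sum_{\substack{y\in Y(\Q)\\H(y)\le X^\eta}}c(y)+O(X^{N-3/2}).$$
The omitted part of the series $c(Y)$ is $O(X^{\eta(M+1-n)})=O(X^{-1/2})$.
\end{proof}

Apply Theorem~\ref{large} with $K=\Q$, with $C=1$, and with $\phi$ the given embedding. Once $\delta n\ge2$, it gives $\mathcal N(A_b;X)=\mathcal N_0(A_b;X)+O(X^{N-2})$. Together with Lemma~\ref{mainterm}, this proves Theorem~\ref{main}.

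\subsection{Images of abelian varieties}

We turn to Theorem~\ref{quot}. Let $\phi:A\to Y$ be finite and surjective, and \'etale outside a finite Galois-stable set $\Sigma\subset Y(\Qb)$. Choose algebraic integer coordinates for the points of $\Sigma$, compatibly with the Galois action, and put
$$\rho(F):=\prod_{s\in\Sigma}F(s)\in\Z.$$
Then $|\rho(F)|\ll X^{\#\Sigma}$ when $H(F)\le X$. The exponent does not depend on $n$.

If $\rho(F)=0$, then $F$ vanishes at some $s\in\Sigma$. If $s$ is rational, then for large $X$ the form $F$ is counted by $\mathcal N_0(Y;X)$. If not, then $F$ vanishes at two distinct conjugates of $s$, and there are $O(X^{N-2})$ such forms.

Now suppose that $\rho(F)\ne0$ and that $F(y)=0$ with $y\in Y(\Q)$. By spreading out, there is a fixed integer $\Delta$ such that $\phi$ extends over $\Z[1/\Delta]$ to a finite morphism that is \'etale outside the closure of $\Sigma$. If $p\nmid\Delta\rho(F)$, then $y$ does not reduce modulo $p$ into this closure.

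A preimage of $y$ is therefore defined over a field $K$ of degree at most $\deg\phi$ that is unramified away from $\Delta\rho(F)$. For large $X$ we have $|\Disc K|\le X^C$, with $C\ge\deg\phi$ independent of $n$. There are at most $X^{C'}$ such fields~\cite{Sc}, again with $C'$ independent of $n$. Summing Theorem~\ref{large} over these fields, with $B$ a point, we obtain
$$\mathcal N(Y;X)=\mathcal N_0(Y;X)+O(X^{N-2})+O(X^{N+C'-\delta n}).$$
Taking $\delta n\ge C'+2$ and using Lemma~\ref{mainterm} proves Theorem~\ref{quot}.

\subsection{A component of the moduli space of surfaces}\label{moduli}

Let $B\subset\P^{14}$ be the space of smooth plane quartics. Let $U\supset B$ be the open set of geometrically integral quartics with at worst nodes; its complement has codimension at least two. The generalized Jacobians form a smooth quasi-projective group scheme $\cJ\to U$ with connected fibers~\cite[\S9.4]{BLR}. Fix any immersion $\cJ\hookrightarrow\P^M$ over $\Q$. This defines the embeddings $J_q\subset\P^M$ used in Corollary~\ref{complete}.

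The bound $O(1/X)$ in that corollary follows by summing Theorem~\ref{main} over $q$, since $c(J_q)$ is bounded.

Next we prove the statement about moduli, working over $\C$. A general surface $S=S_{q,F}$ is smooth, and its canonical bundle $\mathcal O_S(n)$ is ample. By the Lefschetz theorem, $S\hookrightarrow J_q$ is its Albanese map. The class of $S$ is a multiple of the theta class, since this is true for very general $q$.

Let $S'$ be a small deformation of $S$. Its Albanese map is again an embedding, and its image is a divisor whose class is the same multiple of a principal polarization. Jacobians of smooth plane quartics form an open subset of the moduli space of principally polarized abelian threefolds. So the Albanese variety of $S'$ is some $J_{q'}$. After a translation, $S'$ belongs to $|\mathcal O_{J_{q'}}(n)|$. For $n$ large, independently of $q'$, this linear system is cut out by forms of degree $n$. Hence $S'\cong S_{q',F'}$ for some $F'$.

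The image of our irreducible parameter space thus contains a neighborhood of $[S]$ in the moduli space. Its closure is therefore an irreducible component.

\subsection{Local solubility}

It remains to prove that a positive proportion of the varieties in Corollaries~\ref{complete} and~\ref{hasse} are locally soluble. This is a standard application of Ekedahl's sieve~\cite{Ek}, as in~\cite{BBL}. Let $\A^k$ be the space of parameters: the pairs $(q,F)$ in the first case, and the forms $F$ in the second.

Benoist~\cite{Be} bounds the codimension of the set of degree $n$ forms whose section of a given integral projective variety of dimension at least two fails to be an irreducible, generically reduced divisor. This codimension tends to infinity with $n$, uniformly in the variety. For large $n$, it follows that our varieties are geometrically irreducible and generically reduced outside a closed set $Z\subset\A^k$ of codimension at least two. In the first case we must also consider the divisor of singular quartics. There we take sections of the generalized Jacobian, and Bertini's theorem shows that a general $F$ works.

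Spread out $Z$ and the family over $\Z$, away from finitely many primes. By the Lang--Weil estimate and Hensel's lemma, there is a $p_0$ such that, for $p>p_0$, every member whose parameter does not reduce into $Z$ modulo $p$ has a $\Q_p$-point. This condition has $p$-adic density $1-O(p^{-2})$, which is positive if $p_0$ is large.

At each of the remaining places $\nu$, choose a smooth $\Q_\nu$-point of the ambient variety and a hypersurface passing through it transversally. For $Y$, such a point is the image of a general point of $A(\Q_\nu)$. By the implicit function theorem, a nonempty open set of parameters gives varieties soluble over $\Q_\nu$. At the real place this set may be taken to be a cone.

The parameters satisfying these conditions at infinity and at all $p\le w$ thus have density bounded below by a positive constant independent of $w$. By~\cite{Ek}, the upper density of parameters that reduce into $Z$ modulo some $p>w$ tends to $0$ as $w\to\infty$. Hence a positive proportion of the members are locally soluble. This completes the proofs of Corollaries~\ref{complete} and~\ref{hasse}.

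\section{Examples}\label{examples}

\subsection{A fixed abelian variety}

Let $A\subset\P^M$ be a fixed abelian variety over $\Q$ of dimension $g\ge2$ and rank $r$. Then the degree threshold can be made explicit. There are only $O(1)$ clusters in Proposition~\ref{clusters}, and only $O((\log X)^{r/2})$ rational points that are not large. If $n\ge g^2+2g$, then Lemma~\ref{degenerate}(a) and (\ref{percluster}) both give $O(X^{N-2})$. Apply the proof of Lemma~\ref{mainterm} to all the points that are not large. For $\kappa$ large enough, the omitted part of $c(A)$ is $O(1/X)$, and we obtain
$$\mathcal N(A;X)=c(A)X^{N-1}+O\bigl(X^{N-2}(\log X)^r\bigr).$$

For instance, embed the Jacobian of any genus two curve over $\Q$ in $\P^{15}$ by four times its theta polarization. For each $n\ge8$, the sections of degree $n$ are curves of genus $16n^2+1$, and the proportion of them with a rational point is asymptotic to a positive constant times $1/X$.

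\subsection{Kummer surfaces and rational surfaces}

Let $Y\subset\P^3$ be the Kummer quartic of a genus two curve over $\Q$. Its sections of degree $n$ are complete intersections of type $(4,n)$, of genus $2n^2+1$. By Corollary~\ref{hasse}, for each large $n$, 100\% of the locally soluble ones fail the Hasse principle. The rational points of $Y$ come from all the quadratic twists of the Jacobian at once.

Similarly, let $E$ be the curve $y^2=x^3+1$, and let $\mu_3$ act diagonally on $E^g$. The fixed points are isolated, so Theorem~\ref{quot} applies to $E^g/\mu_3$ in any projective embedding. For $g=2$ this is a geometrically rational surface, and for $g=3$ it is a singular Calabi--Yau threefold.

\subsection{The family of all hyperelliptic curves}\label{limits}

Our proof needs a large supply of varieties whose rational points lie in the same Mordell--Weil group. In Corollary~\ref{complete}, about $X^N$ surfaces share each Albanese variety. A curve, by Torelli's theorem, is determined by its polarized Jacobian, and a general hyperelliptic Jacobian has no smaller quotient for many curves to share. So the argument does not apply to the family studied in~\cite{Bh}, and we leave open whether 100\% of its members have no rational point in a fixed genus.

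\end{document}
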